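# Global existence for vortex sheets with surface tension

Claude

*Autonomous unpublished manuscript*

## Abstract

Two incompressible, inviscid, irrotational fluids fill $\mathbb R^2$ or $\mathbb R^3$ and are separated by an interface with surface tension. There is no gravity. We prove that small localized perturbations of the flat interface at rest exist globally and decay, for every ratio of the densities, and that they scatter in $\mathbb R^3$. The proof joins the combination of vector fields and space-time resonances of Germain, Masmoudi and Shatah to an energy built from the Hessian of the Hamiltonian.

## 1. Introduction

We study the long time behavior of the interface between two ideal fluids. For $d=1$ or $2$, the fluids have densities $\rho_\pm\ge0$ and occupy
$$\mathscr D_+=\{(x,z)\in\mathbb R^{d}\times\mathbb R:\ z<h(t,x)\},\qquad \mathscr D_-=\{z>h(t,x)\}.$$
Their velocities $v_\pm=\nabla_{x,z}\phi_\pm$ vanish at infinity and satisfy
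$$\begin{aligned}
&\rho_\pm(\partial_tv_\pm+v_\pm\cdot\nabla v_\pm)=-\nabla p_\pm,\qquad \operatorname{div}v_\pm=0&&\text{in }\mathscr D_\pm,\\
&\partial_th=v_\pm\cdot(-\nabla h,1),\qquad p_--p_+=\kappa:=\nabla\cdot\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}&&\text{on }\{z=h\}.
\end{aligned}$$
Units are chosen so that the surface tension is $1$ and $\rho_++\rho_-=1$. The tangential velocity jumps across the interface, which is thus a vortex sheet. Equal densities give the Kelvin–Helmholtz problem, and $\rho_-=0$ gives capillary water waves.

Let $\psi_\pm$ be the traces of $\phi_\pm$, and set $\psi=\rho_+\psi_+-\rho_-\psi_-$. Write $G(h)\psi_+=(\partial_z\phi_+-\nabla h\cdot\nabla\phi_+)|_{z=h}$ for the Dirichlet–Neumann operator. By Bernoulli's law the system reduces to
$$\begin{cases}
\partial_th=G(h)\psi_+=-G(-h)\psi_-,\\[1mm]
\partial_t\psi=\kappa-\displaystyle\sum_\pm\pm\rho_\pm\Big(\frac12|\nabla\psi_\pm|^2-\frac{(\partial_th+\nabla h\cdot\nabla\psi_\pm)^2}{2(1+|\nabla h|^2)}\Big).
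\end{cases}\tag{VS}$$
These are Hamilton's equations in the canonical variables $(h,\psi)$ (Zakharov [Z], Benjamin and Bridges [BB]) for
$$\mathcal H=\frac12\sum_\pm\rho_\pm\int_{\mathscr D_\pm}|v_\pm|^2+\int_{\mathbb R^d}\big(\sqrt{1+|\nabla h|^2}-1\big).$$
Set
$$\Lambda=|\nabla|,\qquad \mathcal A=-i\Lambda^{3/2},\qquad w=\Lambda h+i\Lambda^{1/2}\psi,\qquad \langle f_1,f_2\rangle=\operatorname{Re}\int f_1\overline{f_2}.$$
With the gradient taken for this inner product, (VS) becomes
$$\partial_tw=\mathcal A\nabla\mathcal H(w)=\mathcal A\big(w+\mathcal N(w)\big),\qquad w(0)=w_0,\tag{1.1}$$
where $\mathcal N$ is at least quadratic. One recovers $h$ and $\psi$ by integrating $\partial_th=\Lambda^{1/2}\operatorname{Im}\nabla\mathcal H$ and $\partial_t\psi=-\Lambda\operatorname{Re}\nabla\mathcal H$.

### 1.1. Known results

Without surface tension, the two-fluid problem is ill-posed in Sobolev spaces; see the survey [BL]. Duchon and Robert [DR] constructed a special class of global solutions in that setting.

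Surface tension restores local well-posedness. This is due to Iguchi, Tanaka and Tani [ITT], Ambrose [A], Ambrose and Masmoudi [AM], Cheng, Coutand and Shkoller [CCS], and Shatah and Zeng [SZ]. Lannes [L] obtained long, finite existence times under a stability criterion. Near a circular sheet, Murgante, Roulley and Scrobogna constructed steady solutions [MRS1] and proved almost global existence [MRS2].

For one fluid much more is known. Small capillary waves are global by Germain, Masmoudi and Shatah [GMS] when $d=2$, and by Ifrim and Tataru [IT] and Ionescu and Pusateri [IP] when $d=1$. For $d=2$, see also [DIPP] for gravity-capillary waves, [W] for finite depth, and [IPT] for gravity waves with nonlocalized data.

Fefferman, Ionescu and Lie [FIL] point out global regularity for two fluids as an open question. We know of no global existence theorem for an open set of data when both densities are positive, in either dimension.

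### 1.2. Main theorem

Let
$$\Sigma=x\cdot\nabla,\qquad S=\tfrac32t\partial_t+\Sigma,\qquad \Omega=x_1\partial_2-x_2\partial_1,$$
where $\Omega$ is omitted if $d=1$. Let $X^0=L^2$ if $d=2$, and $X^0=L^2\cap\dot H^{-7/8}$ if $d=1$. Define $\|f\|_{X^k}=\sum\|\Gamma f\|_{X^0}$, where $\Gamma$ runs over the products of at most $k$ of the fields $\partial_j,\Sigma,\Omega$. Set $X^\infty=\bigcap_kX^k$. If $h_0$ and $\psi_0$ are Schwartz functions, then $w_0\in X^\infty$.

**Theorem 1.1.** *Let $d\in\{1,2\}$ and let $\delta>0$ be small. There is $\epsilon_0>0$, independent of the densities, such that if*
$$w_0\in X^\infty,\qquad \|w_0\|_{X^{60}}\le\epsilon\le\epsilon_0,$$
*then (1.1) has a unique global solution $w\in C^\infty(\mathbb R;X^\infty)$, and $\|w(t)\|_{H^{30}}\lesssim\epsilon\langle t\rangle^\delta$. Moreover:*

*(i) If $d=2$, then $\|\nabla h\|_\infty\lesssim\epsilon\langle t\rangle^{-2/3}$ and $\|\nabla^2(h,\psi)\|_\infty\lesssim\epsilon\langle t\rangle^{-1}$. The solution scatters: there are $w_{\pm\infty}$ with*
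$$\|w(t)-e^{t\mathcal A}w_{\pm\infty}\|_{H^{25}}\lesssim\epsilon|t|^{-1/6}\quad\text{as }t\to\pm\infty.$$

*(ii) If $d=1$, then $\|\partial_x(h,\psi)\|_{W^{1,\infty}}\lesssim\epsilon\langle t\rangle^{-1/2}$, and $|\widehat w(t)|$ converges in $L^2_{\rm loc}(\mathbb R\setminus\{0\})$ as $t\to\pm\infty$.*

**Corollary 1.2.** *Let $d=2$ and fix $w_0$ as above. Then $\rho_-\mapsto w$ is continuous from $[0,1]$ to $L^\infty(\mathbb R;L^2)$. In particular, as $\rho_-\to0$ the two-fluid solution converges to the water wave solution, uniformly for all time.*

**Remark 1.3.** It matters that the fluids are at rest at infinity, since a constant shear between two fluids is linearly unstable at low frequencies. For equal densities gravity is absorbed in the pressure, so the theorem also holds with gravity. We do not treat gravity with unequal densities. For $d=1$ we do not compute the logarithmic phase correction which one expects from [IT, IP].

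### 1.3. Discussion of the difficulties and the method

The central idea comes from [GMS]. Localization is measured only through the symmetries $S$ and $\Omega$, which energy estimates propagate with slow growth. The equation converts this into localization of the profile, and the analysis of space-time resonances then removes the growth. Three difficulties arise here.

*1) Two velocities.* The one-fluid energies of [GMS] rest on a single material derivative. A vortex sheet has two, and their difference produces the negative Kelvin–Helmholtz term. We use instead the Hessian of $\mathcal H$. In the variable $w$ it is a small bounded perturbation of the identity, with the Kelvin–Helmholtz term included. Energies based on the second variation go back to Beyer and Günther [BG]. Rousset and Tzvetkov [RT] combined the Hessian with time differentiation.

*2) Low frequencies for $d=2$.* We assume nothing below the energy level, so we obtain only $t^{-1}\log t$ decay for $\nabla\psi$. A cascade of energy estimates, in the spirit of [GMS], absorbs the logarithm.

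*3) Slow decay for $d=1$.* The cubic terms in the energy identity must be removed by a normal form [S], applied to the energy as in [HITW, IT]. This loses half a derivative in quintic terms. But the cubic terms themselves gain half a derivative; a gain of this kind also appears in [DIPP]. We correct only the frequencies below $t$, where the gain and the loss balance.

## 2. Sketch of the proof

### 2.1. Ideas of the proof

*Vector fields.* Let $Z$ denote any of $\partial_t,\partial_j,S,\Omega$. For a word $\alpha$ of length $|\alpha|$ in these letters, write $w^\alpha=Z^\alpha w$. Since $\mathcal A\Sigma=(\Sigma+\frac32)\mathcal A$, the relation $\partial_tf=\mathcal AF$ implies $\partial_tZf=\mathcal AZF$. Hence, with $\mathcal L=\partial_t-\mathcal A$,
$$\partial_tw^\alpha=\mathcal AZ^\alpha\nabla\mathcal H(w),\qquad \mathcal Lw^\alpha=\mathcal AZ^\alpha\mathcal N.\tag{2.1}$$
As $\mathcal A$ is skew, $\partial_tw^\alpha$ is orthogonal to $Z^\alpha\nabla\mathcal H(w)$. This is the source of our energy identity.

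*Localization of the profile.* The field $S$ commutes with $e^{t\mathcal A}$, so
$$\Sigma\, e^{-t\mathcal A}f=e^{-t\mathcal A}\big(Sf-\tfrac32t\,\mathcal Lf\big).\tag{2.2}$$
Thus $S$ controls a weighted norm of the profile once $\mathcal Lf$ decays roughly like $t^{-1}$ in $L^2$.

*Space-time resonances.* For $d=2$, the quadratic symbols vanish on the space-time resonant set, and we integrate by parts in time or in frequency. For $d=1$ we do the same at the next order, in the quartic form which gives the time derivative of $\int\phi(\xi)|\widehat w|^2d\xi$ after a normal form.

### 2.2. Detailed plan of the proof

By reversibility, it suffices to consider $t\ge0$. Let $P_\lambda$, $\lambda\in2^{\mathbb Z}$, be the Littlewood–Paley projections, and set
$$\|f\|_{B^s}=\sum_\lambda\lambda^s\|P_\lambda f\|_\infty,\qquad Y^r=B^{-1/2}\cap B^r,\qquad Y=Y^1.$$
We use the following sets of words.

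- If $d=2$, then $\mathcal J_k$ consists of all words of length at most $k$, and $\mathcal I=\mathcal J_{30}$.
- If $d=1$, then $\mathcal J_k$ consists of the words of length at most $k$ without $S$. The set $\mathcal I$ consists of $\mathcal J_{30}$ and the words of length at most $15$ containing exactly one $S$.

The energy norm and the decay norm are
$$E(t)=\sum_{\alpha\in\mathcal I}\|w^\alpha\|_{X^0},\qquad
D(t)=\begin{cases}\langle t\rangle\sum_{\beta\in\mathcal J_{20}}\sup_\lambda\lambda^{1/2}\|P_\lambda w^\beta\|_\infty,&d=2,\\[1mm] \langle t\rangle^{1/2}\sum_{\beta\in\mathcal J_{14}}\|w^\beta\|_{Y^5},&d=1.\end{cases}$$
By Bernstein's inequality, $D(t)\lesssim E(t)$ for $t\le1$.

**Proposition 2.1.** *There is $r_0>0$ with the following property. If $w_0\in X^\infty$ and $\|w_0\|_{W^{1,20}}\le r_0$, then (1.1) has a unique solution in $C^\infty([0,t_0];X^\infty)$, where $t_0>0$ depends only on an upper bound for $\|w_0\|_{H^{10}}$. For the data of Theorem 1.1, $E(0)\lesssim\epsilon$.*

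This is proved in Appendix C. Put $\epsilon_1=\sqrt\epsilon$, and assume that on an interval $[0,t_*]$
$$E(t)\le\epsilon_1\langle t\rangle^\delta,\qquad D(t)\le\epsilon_1.\tag{2.3}$$

**Proposition 2.2.** *Under (2.3), $E(t)\lesssim\epsilon\langle t\rangle^\delta$ on $[0,t_*]$.*

**Proposition 2.3.** *Under (2.3), $D(t)\lesssim\epsilon$ on $[0,t_*]$.*

These are proved in Sections 3 and 4, and they improve (2.3) when $\epsilon$ is small. By (3.8) and (3.10) below, (2.3) also keeps $\|w\|_{W^{1,20}}$ small. Global existence follows from Proposition 2.1 and a continuity argument. The remaining assertions of Theorem 1.1 are obtained in Section 4.

### 2.3. Notations

Implicit constants may depend on $\delta$, but not on $\epsilon$, $t_*$ or $\rho_\pm$. We fix a smooth even function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Polar coordinates in frequency give
$$\|xP_\lambda f\|_2\lesssim\lambda^{-1}\sum_{\lambda'\sim\lambda}\|P_{\lambda'}(f,\Sigma f,\Omega f)\|_2.\tag{2.4}$$

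Multilinear operators are multilinear over $\mathbb R$. Writing $f_+=f$ and $f_-=\bar f$, the *symbols* $m_\iota$ of such an operator are defined by
$$\widehat{Q(f_1,\dots,f_n)}(\xi_0)=\sum_{\iota\in\{\pm\}^n}\int_{\xi_1+\dots+\xi_n=\xi_0}m_\iota\prod_j\widehat{(f_j)_{\iota_j}}(\xi_j).$$

For a bilinear interaction with $|\xi_j|\sim\lambda_j$, $j=0,1,2$, we write $\mu=\min\lambda_j$ and $\lambda=\max\lambda_j$. As coordinates we take the smallest frequency $\eta$ and one other frequency $\xi$. A symbol has *size* $A$ if $|\partial_\eta^a\partial_\xi^bm|\lesssim_{a,b} A\mu^{-|a|}\lambda^{-|b|}$. Sizes multiply. The localized symbol then has a kernel of $L^1$ norm $O(A)$, so
$$\|P_{\lambda_0}Q(P_{\lambda_1}f_1,P_{\lambda_2}f_2)\|_{q_0}\lesssim A\|P_{\lambda_1}f_1\|_{q_1}\|P_{\lambda_2}f_2\|_{q_2},\qquad \tfrac1{q_0}=\tfrac1{q_1}+\tfrac1{q_2},\quad 1\le q_j\le\infty.\tag{2.5}$$

The quadratic phases and the group velocity are
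$$\Phi_\iota=|\xi_0|^{3/2}-\iota_1|\xi_1|^{3/2}-\iota_2|\xi_2|^{3/2},\qquad V(\xi)=\tfrac32|\xi|^{-1/2}\xi.$$
By convexity of $|\xi|^{3/2}$,
$$|V(\xi)-V(\xi')|\gtrsim|\xi-\xi'|\,(|\xi|+|\xi'|)^{-1/2}.\tag{2.6}$$
If $Q^\flat$ denotes the operator with symbols $m_\iota/(i\Phi_\iota)$, then
$$\mathcal LQ^\flat(f_1,f_2)=Q(f_1,f_2)+Q^\flat(\mathcal Lf_1,f_2)+Q^\flat(f_1,\mathcal Lf_2).\tag{2.7}$$

Finally, for $d=1$, a trilinear symbol is *tame* if it is a finite sum of real functions $m$, each satisfying one of the following conditions on the sets $\{R^{-1}\le|\xi_0|,\dots,|\xi_3|\le R\}$, $R\ge2$.

- Every derivative of $m$ is bounded by a power of $R$.
- For some $\{i,j,k\}=\{1,2,3\}$, in the coordinates $(\nu,\xi_i,\xi_k)$ with $\nu=\xi_i+\xi_j$, one has $|\partial_\nu^a\partial_{\xi_i,\xi_k}^bm|\lesssim_{a,b}R^{C(a,b)}|\nu|^{1-a}$.

## 3. Energy estimates

### 3.1. The nonlinearity

The next proposition, proved in Appendix B, contains all that we use about the fluids.

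**Proposition 3.1.** *For $\|w\|_{W^{1,20}}$ small, $\mathcal N(w)=\sum_{n\ge2}T_n(w,\dots,w)$, where $\langle T_n(f_1,\dots,f_n),f_0\rangle$ is symmetric in its $n+1$ arguments. Moreover:*

*(a) $\|T_n(f_1,\dots,f_n)\|_q\le C^n\|f_1\|_q\prod_{j\ge2}\|f_j\|_{W^{1,20}}$ for $q=2$ and $q=20$.*

*(b) $T_n$ commutes with translations, rotations and the dilations $f\mapsto f(s\,\cdot)$. Hence $\Sigma$ and all the fields $Z$ obey the Leibniz rule on $T_n$.*

*(c) The symbols of $T_2$ are real and have size $(\mu/\lambda)^{1/2}$.*

*(d) If $d=1$, the symbols of $T_3$ are tame, and $\|T_3(f_1,f_2,f_3)\|_2\lesssim\|f_1\|_Y\|f_2\|_Y\|f_3\|_2$.*

We write $\mathcal N_n=T_n(w,\dots,w)$ and $\mathcal N_{\ge k}=\sum_{n\ge k}\mathcal N_n$. The Leibniz expansion of $Z^\alpha\mathcal N_n$ has $n^{|\alpha|}$ terms, in each of which at most $|\alpha|$ factors differ from $w$. So all sums over $n$ below converge by (a).

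**Lemma 3.2.** *We have*
$$\|\Lambda^sT_2(f_1,f_2)\|_2\lesssim\|f_1\|_{B^s}\|f_2\|_2\quad(s=0,\tfrac12),\qquad \|P_{\lambda_0} T_2(f_1,f_2)\|_\infty\lesssim\|f_1\|_{B^0}\|f_2\|_{B^0}.\tag{3.1}$$

*Proof.* The symbols of $\Lambda^sT_2$ have size $\lambda_1^s(\mu/\lambda_1)^{1/2}$. Fix $\lambda_1$ and apply (2.5). The interactions with $\lambda_1\ll\lambda$ have $\lambda_0\sim\lambda_2$ and are summed by orthogonality. The others have $\lambda\sim\lambda_1$ and form a geometric series in $\mu$. The last bound is immediate from (2.5). ∎

For $d=1$, define $M=T_2^\flat$ and
$$\|f\|_{(a)}=\|\Lambda^{-5/8}\langle\Lambda\rangle^{5/8-a}f\|_2.$$
Note that $\|f\|_2\le\|f\|_{(0)}\lesssim\|f\|_{X^0}$ and $\|\mathcal Af\|_{(1)}\lesssim\|f\|_{H^{1/2}}$.

**Lemma 3.3.** *Let $d=1$. The symbols of $M$ are imaginary and have size $\mu^{-1/2}\lambda^{-1}$. For $a=0,1$,*
$$|\langle M(f_1,f_2),f_0\rangle|\lesssim\|f_1\|_Y\|f_2\|_{(a)}\|f_0\|_{(1-a)},\tag{3.2}$$
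$$\|P_{\lambda_0}\mathcal AM(f_1,f_2)\|_2\lesssim\lambda_0^{7/8}\langle\lambda_0\rangle^a\|f_1\|_Y\|f_2\|_{(a)},\tag{3.3}$$
$$\|P_{\lambda_0}\mathcal AM(f_1,f_2)\|_\infty\lesssim\langle\lambda_0\rangle^{1/2}\|f_1\|_Y\|f_2\|_Y.\tag{3.4}$$

*Proof.* On the line, the moduli of the three frequencies are of the form $r\le s\le r+s$. Hence
$$|\Phi_\iota|\ge(r+s)^{3/2}-s^{3/2}-r^{3/2}\ge\tfrac12rs^{1/2}.$$
If the two largest frequencies enter $\Phi_\iota$ with opposite signs, then $\Phi_\iota$ has size and modulus comparable to $\mu\lambda^{1/2}$. Otherwise both are comparable to $\lambda^{3/2}$. In either case $1/\Phi_\iota$ has size $\mu^{-1}\lambda^{-1/2}$, which proves the first claim.

For (3.2), put $\omega_a(s)=s^{5/8}\langle s\rangle^{a-5/8}$ and fix $\lambda_1$. We must sum the factor $\mu^{-1/2}\lambda^{-1}\omega_a(\lambda_2)\omega_{1-a}(\lambda_0)$. If $\lambda_1\ll\lambda$, it is $O(\lambda_1^{-1/2})$, and we use orthogonality. Its sum over the interactions with $\lambda\sim\lambda_1$ is $O(1+\lambda_1^{-1/4})$. This gives (3.2), and (3.3) follows by duality.

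Finally, the symbols of $\mathcal AM$ have size $(\lambda_0/\mu)^{1/2}\le1+\lambda_0^{1/2}(\lambda_1^{-1/2}+\lambda_2^{-1/2})$, which gives (3.4). ∎

### 3.2. The energy identity

The Hessian of $\mathcal H$ at $w$ is the symmetric operator
$$Kf=f+\sum_{n\ge2}nT_n(f,w,\dots,w),\qquad \|K-I\|_{L^2\to L^2}\lesssim\|w\|_{W^{1,20}}.$$
For $|\alpha|\ge1$ we have $Z^\alpha\nabla\mathcal H(w)=Kw^\alpha+\mathcal R^\alpha$, where $\mathcal R^\alpha$ involves only words shorter than $\alpha$. Define
$$\mathcal E_\alpha=\tfrac12\langle Kw^\alpha,w^\alpha\rangle+\langle\mathcal R^\alpha,w^\alpha\rangle.\tag{3.5}$$
For the empty word, let $\mathcal E_\emptyset=\mathcal H(w)$, which is conserved. By (2.1), $\langle\partial_tw^\alpha,Kw^\alpha+\mathcal R^\alpha\rangle=0$. Therefore
$$\frac d{dt}\mathcal E_\alpha=\tfrac12\langle(\partial_tK)w^\alpha,w^\alpha\rangle+\langle\partial_t\mathcal R^\alpha,w^\alpha\rangle.\tag{3.6}$$
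The right side is a combination of terms
$$\langle T_n(w^{\beta_1},\dots,w^{\beta_n}),w^\alpha\rangle,\qquad \sum_j|\beta_j|=|\alpha|+1,\qquad |\beta_j|\le|\alpha|,\tag{3.7}$$
in which one of the words $\beta_j$ begins with $\partial_t$. No derivative is lost, because $\partial_t$ is one of our vector fields.

Let $\alpha\in\mathcal I$. In (3.7), or in a term of $Z^\alpha\mathcal N$, we single out a *top factor*. If $d=1$ and $\alpha$ contains $S$, it is the factor carrying $S$. Otherwise it is a factor with the longest word. The word of the top factor lies in $\mathcal I$, and all the other words lie in $\mathcal J_{15}$. Unless we say otherwise, the top factor is estimated in $L^2$.

### 3.3. Proof of Proposition 2.2 for $d=2$

By (2.3) and Bernstein's inequality, for $\beta\in\mathcal J_{18}$,
$$\|P_\lambda w^\beta\|_\infty\lesssim\epsilon_1\langle\lambda\rangle^{-2}\min\big(\lambda\langle t\rangle^\delta,\ \lambda^{-1/2}\langle t\rangle^{-1}\big).$$
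We sum over $\lambda$, first interpolating with $L^2$ for the last bound, and obtain
$$\|w^\beta\|_{B^{1/2}}\lesssim\frac{\epsilon_1\log(2+t)}{\langle t\rangle},\qquad \|w^\beta\|_{B^{3/2}}\lesssim\frac{\epsilon_1}{\langle t\rangle},\qquad \|w^\beta\|_{W^{1,20}}\lesssim\epsilon_1\langle t\rangle^{-3/5+\delta}.\tag{3.8}$$
Since $W^{2,20}\subset B^{3/2}$, (2.1) and Proposition 3.1(a) give, for $\beta\in\mathcal J_{14}$,
$$\|\partial_tw^\beta\|_{B^0}\lesssim\|w^\beta\|_{B^{3/2}}+\|Z^\beta\mathcal N\|_{W^{2,20}}\lesssim\epsilon_1\langle t\rangle^{-1}.\tag{3.9}$$

For $k\le30$, let $e_k=\sum_{|\alpha|\le k}\|w^\alpha\|_2$ and $F_k=\sum_{|\alpha|\le k}\mathcal E_\alpha$. By (3.8), $F_k\sim e_k^2$. Let $|\alpha|\le k$. The terms (3.7) with $n\ge3$ contribute $O(\epsilon_1^2\langle t\rangle^{-6/5+2\delta}e_k^2)$. Those with $n=2$ are
$$\langle T_2(\partial_tw^\beta,w^\gamma),w^\alpha\rangle,\qquad |\beta|+|\gamma|=|\alpha|,\qquad |\beta|\le k-1.$$
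If $|\beta|\le14$, such a term is $O(\epsilon_1\langle t\rangle^{-1}e_k^2)$ by (3.1) and (3.9). Otherwise $|\gamma|\le15$, and by symmetry the term equals
$$\langle\Lambda^{1/2}T_2(w^\gamma,w^\alpha),\Lambda^{-1/2}\partial_tw^\beta\rangle.$$
Now $\|\Lambda^{-3/2}\partial_tw^\beta\|_2=\|Z^\beta\nabla\mathcal H\|_2\lesssim e_{k-1}$. By interpolation, $\|\Lambda^{-1/2}\partial_tw^\beta\|_2\lesssim e_k^{2/3}e_{k-1}^{1/3}$. So (3.1) and (3.8) bound the term by $C\epsilon_1\langle t\rangle^{-1}\log(2+t)\,e_k^{5/3}e_{k-1}^{1/3}$. Young's inequality yields the cascade
$$F_0'=0,\qquad F_k'\le\frac{C\epsilon_1}{1+t}\big(F_k+\log^6(2+t)\,F_{k-1}\big).$$
By induction, $F_k\lesssim\epsilon^2(1+t)^{C\epsilon_1}\log^{7k}(2+t)\lesssim\epsilon^2\langle t\rangle^{2\delta}$. ∎

### 3.4. Proof of Proposition 2.2 for $d=1$

**Step 1: bounds on the nonlinearity.** We claim that for $\beta\in\mathcal J_{15}$,
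$$\|w^\beta\|_Y\lesssim\epsilon_1\langle t\rangle^{-1/2},\qquad \|w^\beta\|_{W^{1,20}}\lesssim\epsilon_1\langle t\rangle^{-2/5},\qquad \|\mathcal Lw^\beta\|_Y\lesssim\epsilon_1^2\langle t\rangle^{-1}.\tag{3.10}$$

Suppose that $\|w^\beta\|_{Y^r}\lesssim\epsilon_1\langle t\rangle^{-1/2}$ for $\beta\in\mathcal J_k$, where $(k,r)=(14,5)$ or $(15,3)$. Interpolation with $E$ gives $\|w^\beta\|_{W^{r,20}}\lesssim\epsilon_1\langle t\rangle^{-2/5}$. Hence $\|Z^\beta\mathcal N_{\ge3}\|_{W^{r,20}}\lesssim\epsilon_1^3\langle t\rangle^{-6/5}$. Using the last bound of (3.1) for $\mathcal N_2$, we find
$$\|P_\lambda Z^\beta\mathcal N\|_\infty\lesssim\epsilon_1^2\langle t\rangle^{-1}\langle\lambda\rangle^{-r+1/20},\qquad\text{so}\qquad \|\mathcal Lw^\beta\|_{Y^{r-2}}\lesssim\epsilon_1^2\langle t\rangle^{-1}.$$
The hypothesis holds for $(14,5)$ by (2.3). Since $\partial_t=\mathcal A+\mathcal L$, it then holds for $(15,3)$. This proves (3.10).

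By (3.1) and Proposition 3.1(a) and (d), it follows that for $\alpha\in\mathcal I$
$$\|Z^\alpha\mathcal N_2\|_{H^{1/2}}\lesssim\frac{\epsilon_1E}{\langle t\rangle^{1/2}},\qquad \|Z^\alpha\mathcal N_{\ge3}\|_2\lesssim\frac{\epsilon_1^2E}{\langle t\rangle},\qquad \|Z^\alpha\mathcal N_{\ge4}\|_2\lesssim\frac{\epsilon_1^3E}{\langle t\rangle^{6/5}}.\tag{3.11}$$

**Step 2: the cubic terms.** Let
$$F=\sum_{\alpha\in\mathcal I}\Big(\mathcal E_\alpha+\tfrac12\|\Lambda^{-7/8}\chi(\Lambda)w^\alpha\|_2^2\Big)\sim E^2,\qquad J=\mathcal A\Lambda^{-7/4}\chi^2(\Lambda).$$
The low frequency term has time derivative $-\langle Z^\alpha\mathcal N,Jw^\alpha\rangle$, and $\|Jw^\alpha\|_{(0)}\lesssim E$. Here and in (3.7), the terms with $n\ge3$ contribute $O(\epsilon_1^2\langle t\rangle^{-1}E^2)$, exactly as in (3.11). Up to this error, $F'$ is a finite linear combination of terms
$$\langle T_2(f_1,f_2),f_0\rangle,\qquad f_1=w^\beta,\quad f_2=w^\gamma,\quad f_0\in\{w^\alpha,Jw^\alpha\},$$
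with $\beta\in\mathcal J_{15}$ and $\alpha,\gamma\in\mathcal I$.

For $j=0,2$, let $\tilde f_j=\chi(\Lambda/\langle t\rangle)f_j$. Then $\|\Lambda^{-1/2}(f_j-\tilde f_j)\|_2\lesssim\langle t\rangle^{-1/2}E$. By (3.1) with $s=\frac12$ and by symmetry,
$$\langle T_2(f_1,f_2),f_0\rangle=\langle T_2(f_1,\tilde f_2),\tilde f_0\rangle+O(\epsilon_1\langle t\rangle^{-1}E^2).$$

**Step 3: the correction.** Let $I=\langle M(f_1,\tilde f_2),\tilde f_0\rangle$. By (3.2), $|I|\lesssim\epsilon_1E^2$. By (2.7),
$$I'-\langle T_2(f_1,\tilde f_2),\tilde f_0\rangle=\langle M(\mathcal Lf_1,\tilde f_2),\tilde f_0\rangle+\langle M(f_1,\mathcal L\tilde f_2),\tilde f_0\rangle+\langle M(f_1,\tilde f_2),\mathcal L\tilde f_0\rangle.\tag{3.12}$$
From (2.1) and (3.11),
$$\|\mathcal L\tilde f_2\|_{(1)}\lesssim\|Z^\gamma\mathcal N_2\|_{H^{1/2}}+\langle t\rangle^{1/2}\|Z^\gamma\mathcal N_{\ge3}\|_2+\langle t\rangle^{-1}E\lesssim\langle t\rangle^{-1/2}E,$$
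where the third term comes from differentiating the cutoff. The same bound holds for $\tilde f_0$, because $\|J\mathcal Af\|_{(1)}\lesssim\|f\|_2$. By (3.2) and (3.10), the right side of (3.12) is therefore $O(\epsilon_1\langle t\rangle^{-1}E^2)$.

Subtract from $F$ the corresponding combination of the quantities $I$. We obtain $\tilde F\sim E^2$ with $\tilde F'\lesssim\epsilon_1\langle t\rangle^{-1}\tilde F$. Gronwall's inequality gives $E\lesssim\epsilon\langle t\rangle^{C\epsilon_1}$. ∎

## 4. Decay estimates

We now know that $E\lesssim\epsilon\langle t\rangle^\delta$. This gives Proposition 2.3 for $t\le1$, so we assume $t\ge1$ in this section.

### 4.1. Proof of Proposition 2.3 for $d=2$

**Step 1: decay with a small loss.** Let $g^\alpha=e^{-t\mathcal A}w^\alpha$. For $|\alpha|\le28$, (3.1), (3.8) and Proposition 3.1(a) give
$$\|\mathcal AZ^\alpha\mathcal N_{\ge3}\|_2\lesssim\epsilon t^{-6/5+3\delta},\qquad \|\mathcal Lw^\alpha\|_2\lesssim\epsilon t^{-1+2\delta}.\tag{4.1}$$
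By (2.2), $\|\Sigma g^\alpha\|_2\lesssim\epsilon t^{2\delta}$. For $|\alpha|\le25$, (2.4), the dispersive estimate (A.1) and Bernstein's inequality now give
$$\|xP_\lambda g^\alpha\|_2\lesssim\epsilon t^{2\delta}\lambda^{-1},\qquad \|P_\lambda w^\alpha\|_\infty\lesssim\epsilon t^{-1+2\delta}\lambda^{-1/2},\qquad \|w^\alpha\|_{B^0}\lesssim\epsilon t^{-2/3+2\delta}.\tag{4.2}$$

Following [GMS], split $\mathcal AT_2=Q_S+Q_T$. Here $Q_T$ retains the symbols with $\iota_1=\iota_2$, multiplied by $\chi(100|\xi_1-\xi_2|/|\xi_0|)$. We estimate both parts on pairs $(w^\beta,w^\gamma)$ with $|\beta|+|\gamma|\le25$.

**Step 2: integration by parts in frequency.** At fixed $\xi_0$ we have $\nabla_{\xi_1}\Phi_\iota=V(\iota_2\xi_2)-V(\iota_1\xi_1)$. If $\iota_1=-\iota_2$ and $\lambda_0\ll\lambda$, then by (2.6) this vector has size and modulus comparable to $\lambda_0\lambda^{-1/2}$. On the rest of the support of $Q_S$, both are comparable to $\lambda^{1/2}$. Thus $\nabla_{\xi_1}\Phi_\iota/|\nabla_{\xi_1}\Phi_\iota|^2$ has size $\lambda^{1/2}/\lambda_0$. Its product with the symbol of $Q_S$ has size $(\lambda_0\mu)^{1/2}$.

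Consider a dyadic piece of $Q_S(w^\beta,w^\gamma)$, say with $\lambda_1\le\lambda_2$. Write it in terms of the profiles and integrate by parts once in $\xi_1$. A derivative falling on the symbol costs $\lambda_1^{-1}$, and we then put the first factor in $L^2$. If the derivative falls on a profile, we put that factor in $L^2$. The other factor goes in $L^\infty$. By (2.5) and (4.2), the $L^2$ norm of the piece is
$$\lesssim\epsilon^2t^{-2+4\delta}(\lambda_0\mu)^{1/2}\big(\lambda_1^{-1}\lambda_2^{-1/2}+\lambda_1^{-1/2}\lambda_2^{-1}\big)\lesssim\epsilon^2t^{-2+4\delta}\mu^{-1/2}.$$
Alternatively, (2.5) and Bernstein's inequality at the smallest frequency give the bound $\epsilon^2t^{2\delta}\mu^{3/2}\lambda\langle\lambda\rangle^{-2}$. The geometric mean of the two bounds, with weights $\frac23$ and $\frac13$, contains the factor $\mu^{1/6}\lambda^{1/3}\langle\lambda\rangle^{-2/3}$. This is summable over $\mu\le\lambda$. Therefore
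$$\|Q_S(w^\beta,w^\gamma)\|_2\lesssim\epsilon^2t^{-4/3+4\delta}.\tag{4.3}$$

**Step 3: integration by parts in time.** On the support of $Q_T$, both $|\xi_1|$ and $|\xi_2|$ lie between $0.49|\xi_0|$ and $0.51|\xi_0|$. So $|\Phi_\iota|\sim\lambda^{3/2}$ there, and
$$\|Q_T(f_1,f_2)\|_2\lesssim\|f_1\|_{B^{3/2}}\|f_2\|_2,\qquad \|Q_T^\flat(f_1,f_2)\|_2\lesssim\|f_1\|_{B^0}\|f_2\|_2.\tag{4.4}$$
Both operators are symmetric. By (2.7), (4.1) and (4.2),
$$Q_T(w^\beta,w^\gamma)=\mathcal LQ_T^\flat(w^\beta,w^\gamma)+O_{L^2}(\epsilon^2t^{-5/3+4\delta}),\qquad \|Q_T^\flat(w^\beta,w^\gamma)\|_2\lesssim\epsilon^2t^{-2/3+3\delta}.$$
We integrate $\partial_tg^\alpha=e^{-t\mathcal A}\mathcal Lw^\alpha$, using this together with (4.1) and (4.3). For $|\alpha|\le25$ and $1\le t\le t'\le t_*$ we obtain
$$\|g^\alpha(t')-g^\alpha(t)\|_2\lesssim\epsilon t^{-1/6}.\tag{4.5}$$

**Step 4: sharp decay.** By (4.5), $\|w^\alpha\|_2\lesssim\epsilon$ for $|\alpha|\le25$. In the first bound of (4.4), put the factor with the shorter word in $B^{3/2}$ and use (3.8). With (4.1) and (4.3), this gives $\|\mathcal Lw^\alpha\|_2\lesssim\epsilon t^{-1}$ for $|\alpha|\le25$.

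Now (2.2) gives $\|\Sigma g^\alpha\|_2\lesssim\epsilon$ for $|\alpha|\le24$. By (A.1) and Bernstein's inequality,
$$\|P_\lambda w^\alpha\|_\infty\lesssim\epsilon\min(\lambda,\lambda^{-1/2}t^{-1}),\qquad |\alpha|\le21.$$
This proves Proposition 2.3. Summing over $\lambda$ gives the decay rates in Theorem 1.1(i), and (4.5) gives scattering. ∎

### 4.2. Proof of Proposition 2.3 for $d=1$

In this subsection, the exponents $c,C,c_1,C_1,C_2$ are absolute constants, and $\delta$ is small compared with them. We write $\ell=\max(\lambda,\lambda^{-1})$.

**Step 1: rewriting the equation.** Let $v=w-\mathcal AM(w,w)$. By (2.7),
$$\mathcal Lv=\mathcal A\big(\mathcal N_{\ge3}-2M(w,\mathcal A\mathcal N)\big).\tag{4.6}$$
The symbols of $\mathcal AM$ are homogeneous of degree $0$, so every $Z$ obeys the Leibniz rule on $\mathcal AM$. By (3.3), (3.10) and (3.11), for $\alpha\in\mathcal I$ and $\beta\in\mathcal J_{14}$,
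$$\|P_\lambda(v^\alpha-w^\alpha)\|_2\lesssim\epsilon t^{-1/2+\delta}\lambda^{7/8},\qquad \|P_\lambda\mathcal Lv^\beta\|_2\lesssim\epsilon t^{-1+\delta}\lambda^{7/8}\langle\lambda\rangle.\tag{4.7}$$

From now on $\beta\in\mathcal J_{14}$, and $g^\beta=e^{-t\mathcal A}v^\beta$. The words $\partial_x^{16}Z^\beta$ and $SZ^\beta$ belong to $\mathcal I$. So (2.2), (2.4) and (4.7) give
$$\|P_\lambda g^\beta\|_2\lesssim\epsilon t^\delta\lambda^{7/8}\langle\lambda\rangle^{-16},\qquad \|xP_\lambda g^\beta\|_2\lesssim\epsilon t^\delta\lambda^{-1/8}\langle\lambda\rangle.\tag{4.8}$$
Using $\|f\|_1^2\lesssim\|f\|_2\|xf\|_2$, and then (A.2), we deduce
$$\|P_\lambda g^\beta\|_1\lesssim\epsilon t^\delta\lambda^{3/8}\langle\lambda\rangle^{-15/2},\qquad (\lambda^{-1/2}+\lambda^5)\|P_\lambda v^\beta\|_\infty\lesssim\epsilon t^{-1/2+\delta}\ell^{-1/8}.\tag{4.9}$$
By (3.4), (4.7) and Bernstein's inequality,
$$\|P_\lambda(v^\beta-w^\beta)\|_\infty\lesssim\epsilon\min\big(t^{-1}\langle\lambda\rangle^{1/2},\ t^{-1/2+\delta}\lambda^{11/8}\langle\lambda\rangle^{-16}\big).$$
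Taking the geometric mean and summing, we get
$$\|v^\beta-w^\beta\|_{Y^5}\lesssim\epsilon t^{-3/4+\delta}.\tag{4.10}$$
It remains to remove the factor $t^\delta$ from (4.9).

**Step 2: almost conservation of $|\widehat v|$.**

**Lemma 4.1.** *There is $c>0$ such that, for every real $\phi$ with five bounded continuous derivatives,*
$$\Big|\frac d{dt}\int\phi(\xi)|\widehat v(t,\xi)|^2\,d\xi\Big|\lesssim\epsilon^2t^{-1-c}\|\phi\|_{C^5}.$$

*Proof.* Normalize $\|\phi\|_{C^5}=1$, and write $\phi v$ for $\phi(-i\partial_x)v$. We must bound $\langle\mathcal Lv,\phi v\rangle$. Let
$$\mathcal C(f_1,f_2,f_3)=T_3(f_1,f_2,f_3)-2M(f_1,\mathcal AT_2(f_2,f_3)).$$
By (4.6), (3.11) and (3.2),
$$\langle\mathcal Lv,\phi v\rangle=\langle\mathcal A\mathcal C(w,w,w),\phi v\rangle+O(\epsilon^2t^{-6/5+2\delta}).$$

*Extreme frequencies.* Proposition 3.1(d), (3.1) and (3.2) show that
$$|\langle\mathcal A\mathcal C(f_1,f_2,f_3),\phi f_0\rangle|\lesssim\|f_1\|_Y\|f_2\|_Y\|f_3\|_2\|f_0\|_{H^2}.$$
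Let $2\le R\le2t$ and $u=\sum_{1/R\le\lambda\le R}P_\lambda v$. By (4.7)–(4.10),
$$t^{1/2}\|w-u\|_Y+\|w-u\|_2+\|v-u\|_{H^2}\lesssim\epsilon t^\delta R^{-1/8}.$$
So we may replace $w$ and $v$ by $u$, with an error $O(\epsilon^2t^{-1+4\delta}R^{-1/8})$. Likewise, we may discard any part of the resulting quartic form whose kernel has $L^1$ norm $O(R^{-1})$, since $\|u\|_\infty^2\|u\|_2^2\lesssim\epsilon^4t^{-1+4\delta}$.

*Smoothing the symbol.* The symbols of $\mathcal C$ are tame. For $T_3$ this is Proposition 3.1(d). The symbols of the other term are real, because those of $M$ and $\mathcal AT_2$ are both imaginary. Near $\nu=\xi_2+\xi_3=0$ they carry the factor $|\nu|^{-1/2}|\nu|^{3/2}|\nu|^{1/2}$, with the corresponding bounds on derivatives.

Insert smooth cutoffs to the frequencies of $u$. In each term singular at $\nu=0$, discard the part cut out by $\chi(\nu/\varrho)$. A dyadic decomposition in $\nu$ shows that its kernel has norm $O(R^C\varrho)$, so we take $\varrho=R^{-C-1}$. Since $\mathcal A=-i\Lambda^{3/2}$, we are left with finitely many terms
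$$\operatorname{Im}\int_{\xi_1+\dots+\xi_4=0}m(\xi)\prod_{j=1}^4\widehat{u_{\iota_j}}(\xi_j).\tag{4.11}$$
Here $m$ is real and supported where $R^{-1}\lesssim|\xi_j|\lesssim R$. After increasing $C$, it satisfies $\|m\|_{C^5}\lesssim R^C$.

*The resonant set.* In terms of the profile, (4.11) has the phase $\Psi=\sum_j\iota_j|\xi_j|^{3/2}$. In the coordinates $(\xi_1,\xi_2,\xi_3)$ we have $\partial_j\Psi=V(\iota_j\xi_j)-V(\iota_4\xi_4)$. By (2.6),
$$|\nabla\Psi|\gtrsim R^{-1/2}\mathsf d,\qquad\text{where}\qquad \mathsf d^2=\sum_{j\le3}(\iota_j\xi_j-\iota_4\xi_4)^2.$$
If $\sum_j\iota_j\ne0$, the constraint $\sum_j\xi_j=0$ forces $\mathsf d\gtrsim|\xi_4|\gtrsim R^{-1}$.

Otherwise, relabel so that $\iota=(+,+,-,-)$. Then $\mathsf d$ is comparable to the distance to the line $\{(\xi,\xi,-\xi,-\xi)\}$. Since $m$ is real, conjugating the integral replaces $m$ by
$$m^*(\xi)=m(-\xi_3,-\xi_4,-\xi_1,-\xi_2).$$
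Hence (4.11) is the same integral with the symbol $(m-m^*)/2i$, which vanishes on that line. The part of this symbol cut out by $\chi(\mathsf d/\varrho')$ therefore has a kernel of norm $O(R^C\varrho')$. We discard it, taking for $\varrho'$ a large negative power of $R$.

In every remaining term, $|\nabla\Psi|\gtrsim R^{-C}$. Integrate by parts once along $\nabla\Psi/|\nabla\Psi|^2$, and put two undifferentiated factors in $L^\infty$. This gives the bound
$$R^Ct^{-1}\|\langle x\rangle e^{-t\mathcal A}u\|_2\|u\|_2\|u\|_\infty^2\lesssim\epsilon^4R^{C+1}t^{-2+4\delta}.$$
Altogether,
$$|\langle\mathcal Lv,\phi v\rangle|\lesssim\epsilon^2t^{4\delta}\big(t^{-6/5}+R^{-1/8}t^{-1}+R^{C+1}t^{-2}\big).$$
The choice $R=2t^{1/(2C+2)}$ proves the lemma. ∎

**Step 3: a pointwise bound in frequency.** Let $|\xi|\sim\lambda$ and $t\le t'\le\min(2t,t_*)$. Write $g=e^{-t\mathcal A}v$. By (4.8), the function $|\widehat g(t')|^2-|\widehat g(t)|^2$ has $C^{1/2}$ norm $O(\epsilon^2t^{2\delta}\ell^2)$ near $\xi$. Apply Lemma 4.1 to a bump of integral $1$, centered at $\xi$, of width $t^{-c/7}/(10\ell)$. We find
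$$\big||\widehat g(t',\xi)|^2-|\widehat g(t,\xi)|^2\big|\lesssim\epsilon^2\ell^6\big(t^{2\delta-c/14}+t^{-c/7}\big).$$
Summing over dyadic time intervals removes the restriction $t'\le2t$.

If $Z^\beta=\partial_x^a\partial_t^b$, then
$$v^\beta-\partial_x^a\mathcal A^bv=\sum_{k<b}\mathcal A^{b-1-k}\mathcal L\,\partial_x^a\partial_t^kv.$$
So, on $|\xi|\sim\lambda$, the function $\widehat{g^\beta}-(i\xi)^a(-i|\xi|^{3/2})^b\,\widehat g$ is $O(\epsilon\ell^Ct^{-1+\delta})$ in $L^2$ by (4.7). It is $O(\epsilon\ell^Ct^\delta)$ in $H^1$ by (4.8), hence $O(\epsilon\ell^Ct^{-1/2+\delta})$ in $L^\infty$. We conclude that for some $c_1\in(0,\frac18]$ and $C_1\geq 1$,
$$\big||\widehat{g^\beta}(t',\xi)|-|\widehat{g^\beta}(t,\xi)|\big|\lesssim\epsilon\ell^{C_1}t^{-c_1},\qquad 1\le t\le t'\le t_*.\tag{4.12}$$

**Step 4: sharp decay.** Let $C_2=(C_1+7)/c_1$ and $t_\lambda=\ell^{C_2}$. We claim that
$$(\lambda^{-1/2}+\lambda^5)\|P_\lambda v^\beta(t)\|_\infty\lesssim\epsilon t^{-1/2}\big(\ell^{C_2\delta-1/8}+\ell^{-1}\big).\tag{4.13}$$
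For $t\le t_\lambda$ this follows from (4.9). For $t\ge t_\lambda$, the first bound of (4.9) at time $t_\lambda$ and (4.12) give
$$\|\widehat{P_\lambda g^\beta}(t)\|_\infty\lesssim\epsilon\,\ell^{C_2\delta}\lambda^{3/8}\langle\lambda\rangle^{-15/2}+\epsilon\,\ell^{-7}.$$
Insert this and (4.8) in (A.3), and use $t^{-1/4+\delta}\le t_\lambda^{-1/8}\le\ell^{-8}$. This proves (4.13).

If $C_2\delta\le\frac1{16}$, then (4.13) is summable in $\lambda$. With (4.10) we obtain $D(t)\lesssim\epsilon$. This proves Proposition 2.3 and the decay in Theorem 1.1(ii). The convergence of $|\widehat w|$ follows from (4.12) and (4.7). ∎

## Appendix A. Dispersive estimates for the linear group

For $d=2$ we use the dispersive estimate of [GMS]: for small $s>0$,
$$\|e^{t\mathcal A}f\|_\infty\lesssim|t|^{-1}\sum_{j\le1,\ k\le3}\|(\Lambda^s+\Lambda^{-s})\Lambda^{-1/2}\Sigma^j\Omega^kf\|_2.$$
Applying it to $P_1f$ and rescaling gives
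$$\|e^{t\mathcal A}P_\lambda f\|_\infty\lesssim t^{-1}\lambda^{-1/2}\sum_{j\le1,\ k\le3}\|\Sigma^j\Omega^kf\|_2.\tag{A.1}$$

For $d=1$ we use two standard bounds. The second is of the type used by Hayashi and Naumkin [HN] and in [IP], where decay is likewise deduced from a uniform bound on the Fourier transform of the profile:
$$\|e^{t\mathcal A}P_\lambda f\|_\infty\lesssim t^{-1/2}\lambda^{1/4}\|P_\lambda f\|_1,\tag{A.2}$$
$$\|e^{t\mathcal A}P_\lambda f\|_\infty\lesssim t^{-1/2}\lambda^{1/4}\|\widehat{P_\lambda f}\|_\infty+t^{-3/4}\lambda^{3/8}\|xP_\lambda f\|_2.\tag{A.3}$$

To prove them, rescale to $\lambda=1$. Then (A.2) is van der Corput's lemma. For (A.3), work on one of the two intervals that support $\widehat{P_1f}$, and let $\xi_*$ minimize $|x/t-V(\xi)|$ there. Then $|x/t-V(\xi)|\gtrsim|\xi-\xi_*|$. Estimate the region $|\xi-\xi_*|\le t^{-1/2}$ directly. Elsewhere, integrate by parts once, and apply the Cauchy–Schwarz inequality to the term containing $\partial_\xi\widehat{P_1f}$.

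## Appendix B. Properties of the Hamiltonian

We prove Proposition 3.1.

### B.1. Expansion into multilinear forms

Let $\theta=\nabla h=\nabla\Lambda^{-1}\operatorname{Re}w$ and $\zeta=\Lambda^{1/2}\psi=\operatorname{Im}w$. Map both fluids to the half-space $\{y<0\}$ by setting
$$\varphi_\pm(x,y)=\pm\sqrt{\rho_\pm}\,\phi_\pm(x,h(x)\pm y).$$
Then $\psi=\sum_\pm\sqrt{\rho_\pm}\,\varphi_\pm(\cdot,0)$. Regard $W=(\nabla_{x,y}\varphi_+,\nabla_{x,y}\varphi_-)$ as a function of $x$ with values in the Hilbert space $\mathfrak h=L^2(\mathbb R_-)^{2d+2}$. The kinetic energy is
$$\frac12\sum_\pm\iint\big(|\nabla_x\varphi_\pm\mp\theta\,\partial_y\varphi_\pm|^2+|\partial_y\varphi_\pm|^2\big)=\frac12\langle(I+U)W,W\rangle.$$
Here $U=U_1(\theta)+U_2(\theta,\theta)$ is a symmetric matrix, with $U_1$ linear and $U_2$ quadratic in $\theta(x)$.

The operator
$$\mathsf E\zeta=\big(\sqrt{\rho_\pm}\,\nabla_{x,y}e^{y\Lambda}\Lambda^{-1/2}\zeta\big)_\pm$$
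is an isometry from $L^2$ into the space of pairs of gradients. By Green's formula, the condition on the traces reads $\mathsf E^*W=\zeta$. Let $\Pi$ be the orthogonal projection onto the pairs of gradients with $\mathsf E^*W=0$.

The potentials are harmonic with equal normal velocities exactly when $W$ minimizes the kinetic energy under the constraint $\mathsf E^*W=\zeta$. The minimizer satisfies $\Pi(I+U)W=0$, so $W=(I+\Pi U)^{-1}\mathsf E\zeta$. Consequently
$$\mathcal H=\frac12\|\zeta\|_2^2+\frac12\sum_{k\ge0}(-1)^k\langle U(\Pi U)^k\mathsf E\zeta,\mathsf E\zeta\rangle+\int\big(\sqrt{1+|\theta|^2}-1\big).\tag{B.1}$$
By minimality, the traces $\psi_\pm$ may be held fixed when $h$ is varied. Zakharov's formula for each fluid thus confirms that (VS) is the Hamiltonian system of (B.1).

The quadratic part of (B.1) is $\frac12\|w\|_2^2$. We define $\langle T_n(f_1,\dots,f_n),f_0\rangle$ as $n+1$ times the symmetric polarization of its part of degree $n+1$.

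The operator $\Pi$ is the Helmholtz projection on each half-space, minus $\mathsf E\mathsf E^*$. At frequency $\xi$, the Neumann Green function of the half-space is $(2|\xi|)^{-1}(e^{-|\xi||y-y'|}+e^{|\xi|(y+y')})$. Differentiating it in both variables shows that $\Pi=\Pi_0+\Pi_1$. Here $\Pi_0$ is the constant matrix which selects the $y$-components. The multiplier $\Pi_1(\xi)$ is an integral operator on $\mathfrak h$, whose kernel is a combination of
$$|\xi|\,e^{|\xi|(y+y')}\qquad\text{and}\qquad |\xi|\,e^{-|\xi||y-y'|}\,\mathbf 1_{\pm(y-y')>0},\tag{B.2}$$
with matrix coefficients polynomial in $\xi/|\xi|$ and $\sqrt{\rho_\pm}$.

### B.2. Proof of (a)

By Schur's test, $\|\partial_\xi^a\Pi(\xi)\|_{\mathfrak h\to\mathfrak h}\lesssim|\xi|^{-|a|}$. The multiplier of $\mathsf E$ obeys the same bounds in $\mathfrak h$. By Mikhlin's theorem for Hilbert space valued functions, $\Pi$ is bounded on $L^q(\mathbb R^d;\mathfrak h)$, and $\mathsf E$ maps $L^q$ into this space, for $1<q<\infty$. Both commute with derivatives. So $W^{1,20}(\mathbb R^d;\mathfrak h)$ is stable under $\Pi$ and under multiplication by $W^{1,20}$ functions, and it embeds in $L^\infty(\mathbb R^d;\mathfrak h)$.

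The part of degree $n+1$ of the series in (B.1) consists of at most $2^n$ chains. In a chain, each argument enters either at one end, through $\mathsf E\zeta$, or as a multiplication by $\theta$. Put $f_1$ in $L^q$, $f_0$ in $L^{q'}$, and the other arguments in $W^{1,20}$.

Starting from each end, estimate the chain in $W^{1,20}(\mathbb R^d;\mathfrak h)$ until $f_1$ or $f_0$ is reached. Including that argument produces an element of $L^q(\mathbb R^d;\mathfrak h)$ on one side and of $L^{q'}(\mathbb R^d;\mathfrak h)$ on the other. The part of the chain between them is bounded on $L^q(\mathbb R^d;\mathfrak h)$. Each step costs a fixed constant. The area term in (B.1) is handled by Hölder's inequality. This proves (a).

### B.3. Proof of (b) and (c)

The Hamiltonian is invariant under Euclidean isometries of $x$, and $\mathcal H(w(s\,\cdot))=s^{-d}\mathcal H(w)$. Each homogeneous part inherits these symmetries. Differentiating in the group parameter gives (b).

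Invariance under $x\mapsto-x$ makes the symbols real when they are written in the variables $(\operatorname{Re}w,\zeta)$. Each term contains zero or two factors $\zeta=(w-\bar w)/2i$. So the symbols of all the $T_n$ are also real in the variables $(w,\bar w)$.

The cubic part of (B.1) is $-(\rho_+-\rho_-)\iint\theta\cdot\nabla_x\varphi\,\partial_y\varphi$, with $\varphi=e^{y\Lambda}\psi$. As a form in $(\operatorname{Re}w,\zeta,\zeta)$, at frequencies $\eta_1+\eta_2+\eta_3=0$, its symbol is a fixed multiple of
$$(\rho_+-\rho_-)\,\frac{\eta_1}{|\eta_1|}\cdot\Big(\frac{\eta_2}{|\eta_2|}+\frac{\eta_3}{|\eta_3|}\Big)\frac{|\eta_2|^{1/2}|\eta_3|^{1/2}}{|\eta_2|+|\eta_3|}.$$
If $\eta_1$ is the smallest frequency, the sum of unit vectors has size $\mu/\lambda$. Otherwise the last fraction has size $(\mu/\lambda)^{1/2}$. The remaining factors have size $1$. This proves (c).

### B.4. Proof of (d)

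The quartic part of (B.1) is
$$\tfrac12\langle U_2\mathsf E\zeta,\mathsf E\zeta\rangle-\tfrac12\langle\Pi U_1\mathsf E\zeta,U_1\mathsf E\zeta\rangle-\tfrac18\int\theta^4.$$
We must estimate it with any two arguments in $L^2$ and the other two in $Y$. For some $c>0$,
$$\|\mathsf EP_\lambda\zeta(\cdot,y)\|_\infty\lesssim\lambda^{1/2}e^{c\lambda y}\|P_\lambda\zeta\|_\infty.$$
Hence $\mathsf E$ maps $Y$ into $L^1_yL^\infty_x\cap L^2_yW^{1,\infty}_x$, which embeds in $L^\infty(\mathbb R;\mathfrak h)$. Hölder's inequality and the $L^2$ bound for $\Pi$ now settle every case, except the one where both $Y$ arguments lie on the same side of $\Pi_1$.

In that case, $W=U_1(\theta)\mathsf E\zeta$ has norm $O(\|\theta\|_Y\|\zeta\|_Y)$ in $L^1_yL^\infty_x\cap L^2_yW^{1,\infty}_x$. By (B.2), the kernel of $P_\lambda\Pi_1$ has $L^1_x$ norm $O(\lambda e^{-c\lambda|y-y'|})$. Young's inequality in $y$ gives
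$$\|P_\lambda\Pi_1W\|_{L^2_yL^\infty_x}\lesssim\min(\lambda^{1/2},\lambda^{-1})\|\theta\|_Y\|\zeta\|_Y.$$
Summing over $\lambda$ bounds $\Pi_1W$ in $L^\infty(\mathbb R;\mathfrak h)$, which proves the estimate.

It remains to examine the symbol. Let $a,b$ be the moduli of the frequencies of the two factors $\zeta$. Let $\nu$ be the frequency at which $\Pi_1$ acts; up to sign, it is the sum of two input frequencies. Integrate (B.2) against $e^{ay+by'}$. Each term of the symbol is then a product of a constant, signs of the four frequencies, and one of
$$1,\qquad \frac{\sqrt{ab}}{a+b},\qquad \frac{\sqrt{ab}\;\tilde\nu}{(a+|\nu|)(b+|\nu|)},\qquad \frac{\sqrt{ab}\;\tilde\nu}{(a+b)(a+|\nu|)},\qquad \frac{\sqrt{ab}\;\tilde\nu}{(a+b)(b+|\nu|)},$$
where $\tilde\nu$ is $\nu$ or $|\nu|$. The total symbol is real, so the constants may be taken real. Each of these terms is tame. ∎

## Appendix C. Local existence and dependence on the densities

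**Proof of Proposition 2.1.** Choose $r_0$ so that Proposition 3.1 applies, and $\|K-I\|\le\frac12$, whenever $\|w\|_{W^{1,20}}\le2r_0$. For $0<\sigma\le1$, consider
$$\partial_tw=\mathcal A_\sigma\nabla\mathcal H(w),\qquad \mathcal A_\sigma=\mathcal A\langle\sigma\Lambda\rangle^{-3/2}.\tag{C.1}$$
Since $H^2\subset W^{1,20}$, this is a smooth ordinary differential equation on $\{w\in X^k:\|w\|_{W^{1,20}}<2r_0\}$ for every $k\ge4$. For $k\ge5$, the right side grows at most linearly in the $X^k$ norm as long as the $X^{k-1}$ norm is bounded. So the lifespan does not depend on $k$. We derive bounds uniform in $\sigma$.

*Step 1: words without $S$ and $\Omega$.* Define $e_k$ and $F_k$ as in Section 3.3, using only these words. The identity (3.6) holds for (C.1). Each time derivative costs at most two space derivatives, so $e_5(0)$ is controlled by $\|w_0\|_{H^{10}}$. For $k\ge5$, Proposition 3.1(a) gives
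$$e_k^2\le CF_k+C(e_{k-1}),\qquad F_k'\le C(e_{\max(5,k-1)})(1+e_k^2),\qquad |e_4'|+\|\partial_tw\|_{W^{1,20}}\lesssim e_5,$$
where $C(\cdot)$ denotes increasing functions. A continuity argument bounds $e_5$, and keeps $\|w\|_{W^{1,20}}\le\frac32r_0$, up to a time $t_0$ depending only on a bound for $\|w_0\|_{H^{10}}$. Induction and Gronwall's inequality then bound every $e_k$ on $[0,t_0]$.

*Step 2: general words.* We use induction on the number $j$ of letters $S,\Omega$ in $\alpha$, and for fixed $j$ on $|\alpha|$.

If $\partial_tf=\mathcal A_\sigma F$, then $\partial_t(S-b)f=\mathcal A_\sigma SF$, where $b=\frac32\sigma^2\Lambda^2\langle\sigma\Lambda\rangle^{-2}$. The operator $b$ and its iterated commutators with $S$ are uniformly bounded. So $\partial_tw^\alpha-\mathcal A_\sigma Z^\alpha\nabla\mathcal H$ involves only words with fewer letters $S$, and is bounded in $L^2$ by induction.

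In a term of $\mathcal R^\alpha$ or of (3.7), at most one factor carries $j$ letters $S,\Omega$. We put it in $L^2$; the other factors are bounded in every $H^k$ by induction. Thus $\mathcal R^\alpha$ is bounded, and (3.6) gives a linear Gronwall inequality for the words under consideration. This bounds all $w^\alpha$ in $L^2$ on $[0,t_0]$. Since $\Sigma=S-\frac32t\partial_t$, and $\mathcal A_\sigma:H^2\to X^0$ is uniformly bounded, all time derivatives of $w$ are bounded in every $X^k$.

*Step 3: differences.* Let $w_1,w_2$ obey these bounds and solve (1.1) up to errors whose difference is $r$. Let $f=w_1-w_2$, and let $\bar K$ be the average of the Hessian over the segment $[w_1,w_2]$. Then $\partial_tf=\mathcal A\bar Kf+r$, so
$$\frac d{dt}\langle\bar Kf,f\rangle=\langle(\partial_t\bar K)f,f\rangle+2\langle\bar Kf,r\rangle\lesssim\|f\|_2^2+\|r\|_2^2.\tag{C.2}$$
Solutions of (C.1) solve (1.1) up to $O_{L^2}(\sigma)$. By (C.2), they converge in $C([0,t_0];L^2)$ as $\sigma\to0$, and by interpolation in every $H^k$. The limit solves (1.1) and inherits the bounds of Step 2. Uniqueness also follows from (C.2).

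Finally, for the data of Theorem 1.1, the equation and Proposition 3.1 give $\|\partial_t^jw(0)\|_{X^{60-2j}}\lesssim\epsilon$ for $j\le30$, by induction on $j$. Hence $E(0)\lesssim\epsilon$. ∎

**Proof of Corollary 1.2.** The operators $\mathsf E$ and $\Pi$ are polynomials in $\sqrt{\rho_\pm}$, and the bounds of Appendix B are uniform. So $\mathcal A\nabla\mathcal H(w)\in L^2$ depends continuously on $\rho_-$, uniformly for $w$ bounded in $H^4$ and small in $W^{1,20}$. By (C.2), the solution depends continuously on $\rho_-$ in $C([0,t_1];L^2)$, for each $t_1\geq 1$. For $t\ge t_1$, (4.5) shows that any two of these solutions satisfy
$$\|w_1(t)-w_2(t)\|_2\le\|w_1(t_1)-w_2(t_1)\|_2+C\epsilon\,t_1^{-1/6}.$$
Since $t_1$ is arbitrary, the corollary follows. ∎
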